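\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\begin{document}

\title{On Affine Surface Measure and Convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convolution with the affine surface measure of a convex surface in $\R^3$ is shown to map $L^{4/3}$ into $L^4$, with norm bounded by an absolute constant. No smoothness, finite type or multiplicity hypothesis is made. This settles, for convex surfaces in $\R^3$, a problem going back to Drury and Oberlin. All measures on a convex surface with this mapping property are characterized, and an analogous inequality for $L_p$ affine surface measure, $p\geq2$, is proved in every dimension.
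\end{abstract}

\maketitle

\section{Introduction}

Affine surface area was extended from smooth to arbitrary convex bodies by Leichtwei{\ss} \cite{Lei}, Sch\"utt \& Werner \cite{SW}, and Lutwak \cite{Lu91}. Its $L_p$ versions were developed by Lutwak \cite{Lu96} and Hug \cite{Hug}, and its place among valuations was determined by Ludwig \& Reitzner \cite{LR}. The underlying measure is also used in harmonic analysis, where it compensates for vanishing curvature. For Fourier restriction, see e.g., Sj\"olin \cite{Sj}, Carbery \& Ziesler \cite{CZ}, and Li \cite{Li}. For convolution, see e.g., Drury \cite{Dr}, Oberlin \cite{Ob99,Ob00}, Gressman \cite{Gr13,Gr19}, and Lee \& Oh \cite{LO}. The present paper deals with convolution, for convex bodies about whose boundary nothing is assumed.

\begin{definition}
Let $K\subset\R^n$ be a convex body with generalized Gauss curvature $H_K$. The affine surface measure of $K$ is the measure on $\partial K$ given by
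\[
d\mu_K=H_K^{\frac1{n+1}}\,d\HH^{n-1}.
\]
Its total mass is the affine surface area $\Omega(K)$.
\end{definition}

If $\partial K$ is smooth and $H_K>0$ everywhere, then by a theorem of Littman \cite{Lit},
\begin{equation}\label{eq_problem}
\|\mu_K*f\|_{n+1}\leq C\|f\|_{\frac{n+1}{n}},
\end{equation}
with $C$ depending on $K$. The best constant in \eqref{eq_problem} does not change when $K$ is replaced by an affine image. The problem of proving such estimates for degenerate curves and hypersurfaces, with uniform constants, goes back to Drury \cite{Dr} and Oberlin \cite{Ob99,Ob00}. For convex bodies it reads: does \eqref{eq_problem} hold for all $K$, with $C$ depending only on $n$?

Two methods have been applied to this question. The first is geometric. It needs a bound for the number of points in which $n$ translates of the hypersurface meet transversally. Under a multiplicity hypothesis of this kind, Oberlin \cite{Ob00} proved the restricted weak type form of \eqref{eq_problem}, and Gressman \cite{Gr13} obtained strong type estimates. Convexity supplies the bound in the plane, but not in $\R^3$. For example, the translates of the graph of $t_1^2+t_2^2$ by the vectors $-(a,0,a^2)$, $a=0,1,2$, share a parabola. Adding a small multiple of $\sin Nt_2$ to the function near the line $t_1=2$ preserves convexity and creates a number of transversal intersections of order $N$ in a fixed ball.

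The second method uses the decay of damped oscillatory integrals. In this way Lee \& Oh \cite{LO} proved \eqref{eq_problem} in $\R^3$ and $\R^4$ for convex hypersurfaces that are analytic and of finite type, with a constant depending on the hypersurface. The decay estimate on which this rests fails for general convex hypersurfaces; see \cite{CZ,LO}.

The main result below answers the question in $\R^3$.

\begin{theorem}\label{thm_main}
There is an absolute constant $C$ such that, for every convex body $K\subset\R^3$ and every $f\in L^{4/3}(\R^3)$,
\begin{equation}\label{eq_main}
\|\mu_K*f\|_4\leq C\|f\|_{4/3}.
\end{equation}
The same inequality holds for the measure $(\det\nabla^2\phi(t))^{1/4}dt$ on the graph of any convex function $\phi$ on an open convex subset of $\R^2$.
\end{theorem}

Interpolation with Young's inequality gives every pair of exponents that is admissible for the sphere.

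\begin{cor}
Suppose $(1/q_1,1/q_2)$ lies in the closed triangle with vertices $(0,0)$, $(1,1)$, $(3/4,1/4)$. Then, for every convex body $K\subset\R^3$,
\[
\|\mu_K*f\|_{q_2}\leq C\,\Omega(K)^{1-\frac2{q_1}+\frac2{q_2}}\|f\|_{q_1}.
\]
\end{cor}

In Section \ref{sec_further} it will be shown that, up to a constant factor, $\mu_K$ is the largest measure on $\partial K$ satisfying \eqref{eq_main}.

There is also an $L_p$ version. Suppose $K$ contains the origin in its interior. Write $h_K$ for its support function, $\nu_K$ for its Gauss map and $K^*$ for its polar body. The $L_p$ affine surface area $\Omega_p(K)$ is the total mass of
\[
d\mu_{p,K}=H_K^{\frac p{n+p}}\,(h_K\circ\nu_K)^{\frac{(1-p)n}{n+p}}\,d\HH^{n-1}.
\]

\begin{theorem}\label{thm_Lp}
Suppose that $n\geq2$ and $p\geq2$, or that $n=3$ and $p\geq1$. For every convex body $K\subset\R^n$ containing the origin in its interior,
\begin{equation}\label{eq_Lp}
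\|\mu_{p,K}*f\|_{n+p}^{n+p}\leq C_n\,\big(nV(K^*)\big)^{p-1}\,\|f\|_{\frac{n+p}{n}}^{n+p},
\end{equation}
where $C_n$ depends only on $n$.
\end{theorem}

The case $n\geq4$, $1\leq p<2$, which contains \eqref{eq_problem} in higher dimensions, is not settled here. See Remark \ref{rem_higher}.

The starting point is Zhao's representation \cite{Zh} of $\Omega_p$ through the curvature measures $C_0$ and $C_{n-1}$:
\begin{equation}\label{eq_zhao}
\Omega_p(K)=\inf_{g>0}\left(\int_{\partial K}g^{-n}\,dC_0\right)^{\frac p{n+p}}\left(\int_{\partial K}g^p\,(h_K\circ\nu_K)^{1-p}\,dC_{n-1}\right)^{\frac n{n+p}}.
\end{equation}
The idea borrowed from \cite{Zh} is to split the affine surface measure between these two measures by a free weight $g$, and to carry the $C_0$ part to the sphere by the Gauss map. Here $g$ will be a Euclidean norm of $\nu_K$, adapted to the function being convolved. The $C_{n-1}$ part is then governed by convolutions with $\nu_K\otimes\nu_K\,dC_{n-1}$. These are dominated by Hessians of convex functions with bounded gradient, so their determinants have bounded integral. This fact replaces the multiplicity hypothesis, and it gives Theorem \ref{thm_Lp} for $p\geq2$ directly (Section \ref{sec_hessian}).

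For $p=1$ one also needs a lower bound for such a determinant. Think of the pairs $(x,y)$ with $x-y\in\partial K$ as the edges of a bipartite graph, each labelled by a normal vector of $K$. The labels at a single vertex may be almost coplanar. However, when the edges are weighted by a nearly extremal pair of functions, the graph has an expansion property. In Section \ref{sec_transversal} this is shown to force the labels at the two ends of an edge, taken together, to span $\R^3$ for many edges. Theorem \ref{thm_main} is deduced in Section \ref{sec_endpoint}.

\section{Preliminaries}

General references are \cite{Sch} for convex bodies and \cite{EG} for convex functions. Volume is denoted by $V$, the volume of the unit ball of $\R^n$ by $\omega_n$, and the Euclidean norm by $|\cdot|$. If $L$ is a convex body with the origin in its interior, then $\|\cdot\|_L$ is its gauge function. Symmetric matrices are ordered as quadratic forms and carry the inner product $\langle A,B\rangle=\tr(AB)$, with norm $|A|$. The smallest eigenvalue of $A$ is $\lambda_{\min}(A)$. The letters $c,C$ stand for positive absolute constants that may change from line to line, and constants in $O(\cdot)$ are absolute.

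The Gauss map $\nu_K$ is defined at the regular boundary points of $K$, hence $\HH^{n-1}$ almost everywhere on $\partial K$. The measure $C_{n-1}(K,\cdot)$ is the restriction of $\HH^{n-1}$ to $\partial K$. The measure $C_0(K,\cdot)$ assigns to a Borel set the measure of its spherical image. The absolutely continuous part of $C_0$ with respect to $C_{n-1}$ has density $H_K$ (see e.g., Section 2 of \cite{Zh}). Therefore, for every Borel function $\psi\geq0$ on $S^{n-1}$,
\begin{equation}\label{eq_gauss}
\int_{\partial K}\psi(\nu_K)H_K\,d\HH^{n-1}\leq\int_{S^{n-1}}\psi\,d\HH^{n-1}.
\end{equation}
In particular, the points whose normals lie in a given hyperplane form a $\mu_K$ null set. Moreover, for every positive definite matrix $P$,
\begin{equation}\label{eq_ellipsoid}
\int_{\partial K}\langle P\nu_K,\nu_K\rangle^{-\frac n2}H_K\,d\HH^{n-1}\leq n\omega_n(\det P)^{-\frac12}.
\end{equation}

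The distributional Hessian $D^2u$ of a convex function $u$ is a measure with values in the positive semidefinite matrices. The density $\nabla^2u$ of its absolutely continuous part agrees almost everywhere with Alexandrov's second derivative. The Hessians of the standard mollifications of $u$ converge to $\nabla^2u$ almost everywhere. Where $\partial K$ is the graph of a convex function $\phi$,
\begin{equation}\label{eq_graph}
d\mu_K=(\det\nabla^2\phi(t))^{\frac1{n+1}}\,dt.
\end{equation}
If $u:\R^n\to\R$ is convex and $\nabla u$ lies almost everywhere in a convex body $L$, then
\begin{equation}\label{eq_MA}
\int_{\R^n}\det\nabla^2u\,dx\leq V(L).
\end{equation}
For smooth $u$ this holds because $\nabla u$ is injective on $\{\det\nabla^2u>0\}$. The general case follows by mollification and Fatou's lemma.

Littman's theorem will be used only to know that certain norms are finite.

\begin{theorem}[Littman \cite{Lit}]\label{thm_littman}
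Let $\phi$ be a $C^\infty$ function on an open set $D\subset\R^2$ with $\det\nabla^2\phi>0$, and let $\chi\in C_c^\infty(D)$. Then convolution with the measure $\chi(t)dt$ on the graph of $\phi$ is bounded from $L^{4/3}(\R^3)$ to $L^4(\R^3)$.
\end{theorem}

A random vector $U$ in $\R^3$ will be called \emph{diffuse} if it lies in each plane through the origin with probability zero. The next lemma is known; see Tyler \cite{Ty} and B\"or\"oczky, Lutwak, Yang \& Zhang \cite{BLYZ}.

\begin{lemma}\label{lem_isotropic}
If $U$ is diffuse, then there is $T\in\SL(3)$ such that $\nu=TU/|TU|$ satisfies $\E\,\nu\otimes\nu=I/3$.
\end{lemma}

\begin{proof}
We may assume $|U|=1$. By compactness, there is $\varepsilon>0$ such that $\PP(|\langle U,e\rangle|\leq\varepsilon)\leq1/4$ for all unit vectors $e$. If $T\in\SL(3)$ has operator norm $t$, then $|TU|\geq t^{-2}$ always, and $|TU|\geq\varepsilon t$ with probability at least $3/4$. Hence $\E\log|TU|\to\infty$ as $t\to\infty$, and $\E\log|TU|$ attains a minimum. Differentiating at a minimizer along $e^{\tau S}T$ gives $\E\langle S\nu,\nu\rangle=0$ for every symmetric $S$ with trace zero.
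\end{proof}

\section{Curvature Measures and Convolution}\label{sec_hessian}

In this section the $C_{n-1}$ part of \eqref{eq_zhao} is estimated, and Theorem \ref{thm_Lp} is proved for $p\geq2$.

Let $K,L\subset\R^n$ be convex bodies, with the origin in the interior of $L$. For an integrable function $F\geq0$ define, for almost every $x$,
\begin{align*}
\mathcal A_LF(x)&=\int_{\partial K}F(x-z)\,\frac{\nu_K(z)\otimes\nu_K(z)}{\|\nu_K(z)\|_L}\,d\HH^{n-1}(z),\\
\mathcal B_LF(x)&=\int_{\partial K}F(x+z)\,\frac{\nu_K(z)\otimes\nu_K(z)}{\|\nu_K(z)\|_L}\,d\HH^{n-1}(z).
\end{align*}

\begin{lemma}\label{lem_det}
Let $\alpha,\beta$ be probability densities on $\R^n$ and let $z_0\in\R^n$. Then
\begin{align}
\int_{\R^n}\det\mathcal A_L\beta(x)\,dx&\leq V(L),\label{eq_det1}\\
\int_{\R^n}\det\big(\mathcal A_L\beta(x)+\mathcal B_L\alpha(x-z_0)\big)\,dx&\leq V(L-L).\label{eq_det2}
\end{align}
\end{lemma}

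\begin{proof}
Consider the convex Lipschitz function
\[
\Phi(x)=\max_{w\in L}\big(\langle x,w\rangle-h_K(w)\big).
\]
Its subdifferential at $x$ is the set of maximizers, a subset of $L$. On $K$ we have $\Phi=0$. Outside $K$ we have $\Phi>0$, and there every maximizer lies in $\partial L$, by homogeneity.

At a regular point $z\in\partial K$ the maximizers form the segment from the origin to $\nu_K(z)/\|\nu_K(z)\|_L$. The subdifferential has a closed graph, so $\nabla\Phi(x)$ tends to $\nu_K(z)/\|\nu_K(z)\|_L$ as $x\to z$ from outside $K$. Thus $\nabla\Phi$, which has locally bounded variation, has inner trace $0$ and outer trace $\nu_K/\|\nu_K\|_L$ on $\partial K$. By the jump formula \cite[Theorem 3.77]{AFP}, the restriction of $D^2\Phi$ to $\partial K$ is
\[
\frac{\nu_K\otimes\nu_K}{\|\nu_K\|_L}\,d\HH^{n-1}.
\]
The remaining part of $D^2\Phi$ is positive semidefinite.

Now set
\[
u(x)=\int\big(\Phi(x-y)-\Phi(-y)\big)\beta(y)\,dy,\qquad
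v(y)=\int\big(\Phi(x-y)-\Phi(x)\big)\alpha(x)\,dx.
\]
These functions are convex, with $\nabla u\in L$ and $\nabla v\in-L$. By the preceding paragraph, $\nabla^2u\geq\mathcal A_L\beta$ and $\nabla^2v\geq\mathcal B_L\alpha$ almost everywhere. The determinant is monotone on positive semidefinite matrices. Hence \eqref{eq_det1} and \eqref{eq_det2} follow from \eqref{eq_MA}, applied to $u$ and to $u+v(\cdot-z_0)$.
\end{proof}

The next lemma reduces Theorem \ref{thm_Lp} to the cases $p=2$ and $(n,p)=(3,1)$. In the rest of this section $h=h_K\circ\nu_K$.

\begin{lemma}\label{lem_monotone}
If \eqref{eq_Lp} holds for $K$ and $p=p_0$, then it holds for $K$ and all $p\geq p_0$, with the same $C_n$.
\end{lemma}

\begin{proof}
Let $d\sigma=H_Kh^{-n}d\HH^{n-1}$. By \eqref{eq_gauss}, $\sigma(\partial K)\leq nV(K^*)$. For a Borel function $F\geq0$ and $H_K(z)>0$, put $G_x(z)=F(x-z)h(z)^{n+1}/H_K(z)$. Then
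\[
\big(\mu_{p,K}*F^{\frac n{n+p}}(x)\big)^{n+p}=\left(\int G_x^{\frac n{n+p}}\,d\sigma\right)^{n+p}
\leq\sigma(\partial K)^{p-p_0}\left(\int G_x^{\frac n{n+p_0}}\,d\sigma\right)^{n+p_0}
\]
by H\"older's inequality. The last factor equals $(\mu_{p_0,K}*F^{n/(n+p_0)}(x))^{n+p_0}$. Integrate in $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Lp} for $p\geq2$]
By Lemma \ref{lem_monotone} we may take $p=2$, and by homogeneity $f=\beta^{n/(n+2)}$ for a probability density $\beta$. Choose $L=K^*$, so that $\|\nu_K\|_L=h$. (The matrix $\mathcal A_L\beta(x)$ is then a weighted form of the one defining the ellipsoid of Lutwak, Yang \& Zhang \cite{LYZ}.)

Fix $x$ for which $\mathcal A_L\beta(x)$ is finite. Let $P=\mathcal A_L\beta(x)+\varepsilon I$ and $g=\langle P^{-1}\nu_K,\nu_K\rangle^{1/2}$. By H\"older's inequality, arranged as in \eqref{eq_zhao}, and by \eqref{eq_ellipsoid},
\begin{align*}
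(\mu_{2,K}*f(x))^{n+2}
&\leq\left(\int_{\partial K}g^{-n}H_K\,d\HH^{n-1}\right)^2\left(\int_{\partial K}\beta(x-z)\frac{g(z)^2}{h(z)}\,d\HH^{n-1}(z)\right)^n\\
&\leq n^2\omega_n^2\,(\det P)\,\big(\tr(P^{-1}\mathcal A_L\beta(x))\big)^n\leq n^{n+2}\omega_n^2\det P.
\end{align*}
Let $\varepsilon\to0$ and integrate, using \eqref{eq_det1}. This gives \eqref{eq_Lp} with $C_n=n^{n+1}\omega_n^2$.
\end{proof}

\section{Transversality of Normal Vectors}\label{sec_transversal}

No convex body appears in this section. Throughout, $X$ and $Y$ are random variables on a probability space with measure $\PP$. Later they will be the two ends of a random edge. We consider events $G$ such that
\begin{equation}\label{eq_hyper}
\E[\one_G\,ab]\leq50\,\|a\|_{4/3}\|b\|_{4/3}\quad\text{for all }a=a(X)\geq0,\ b=b(Y)\geq0,
\end{equation}
where the norms are taken with respect to $\PP$. This property passes to subsets of $G$.

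\begin{definition}
The pair $(X,Y)$ is $\varepsilon$-mixing under a probability measure $\QQ$ if
\[
\Cov_\QQ(u,v)\leq\tfrac7{40}\big(\Var_\QQ u+\Var_\QQ v\big)+\varepsilon
\]
for all $u=u(X)$ and $v=v(Y)$ with $|u|,|v|\leq1$.
\end{definition}

It is classical that hypercontractivity with constant one bounds correlations; see e.g., Ahlswede \& G\'acs \cite{AG}. The constant in \eqref{eq_hyper} is larger than one, but this can be repaired by a change of measure.

\begin{lemma}\label{lem_mixing}
For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Suppose $G$ satisfies \eqref{eq_hyper} and $\PP(G)=\delta>0$. Then there is a probability measure $d\QQ=q\,d\PP$, with $0\leq q\leq C_\varepsilon\delta^{-161}\one_G$, under which $(X,Y)$ is $\varepsilon$-mixing.
\end{lemma}

\begin{proof}
Let $r=27/20$ and $0<\eta<4^{-6}$. Let $m$ be the supremum of $\E[\one_Gab]$ over all $a(X),b(Y)\geq0$ with $\|a\|_r,\|b\|_r\leq1$. Then $\delta\leq m\leq50$. Choose $a,b$ for which the value is at least $(1-\eta)m$.

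For $t>0$ we have $\|a\one_{\{a>t\}}\|_{4/3}\leq t^{1-3r/4}=t^{-1/80}$, and likewise for $b$. Take $t=(100/(\eta\delta))^{80}$. By \eqref{eq_hyper}, setting $a$ and $b$ equal to zero where they exceed $t$ lowers the value by at most $\eta\delta\leq\eta m$. By the definition of $m$, the truncated functions have $L^r$ norms at least $1-2\eta$. After normalizing them, we have
\[
\|a\|_r=\|b\|_r=1,\qquad a,b\leq2t,\qquad m_1:=\E[\one_Gab]\geq(1-2\eta)m.
\]
Set $q=\one_Gab/m_1$. Then $q\leq8t^2\delta^{-1}\one_G$, which is a bound of the required form once $\eta$ is fixed in terms of $\varepsilon$.

Let $|u(X)|,|v(Y)|\leq2$ and $0<\tau\leq1/4$. Applying the definition of $m$ to $a(1+\tau u)$ and $b(1+\tau v)$ gives
\begin{equation}\label{eq_variation}
(1-2\eta)\,\E_\QQ[(1+\tau u)(1+\tau v)]\leq\big(\E[a^r(1+\tau u)^r]\big)^{\frac1r}\big(\E[b^r(1+\tau v)^r]\big)^{\frac1r}.
\end{equation}
Take $v=0$ and $\tau=\eta^{1/2}$, and expand to first order, for both $u$ and $-u$. This shows that $\E[a^ru]=\E_\QQ u+O(\eta^{1/2})$ for every $u(X)$ bounded by $2$. The same is true for $b$. Since $(1+\tau u)^r$ and $(1+\tau v)^r$ lie between $1/4$ and $2$, inequality \eqref{eq_variation} becomes
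\[
\E_\QQ[(1+\tau u)(1+\tau v)]\leq\big(\E_\QQ(1+\tau u)^r\big)^{\frac1r}\big(\E_\QQ(1+\tau v)^r\big)^{\frac1r}+O(\eta^{1/2}).
\]
If $\E_\QQ u=\E_\QQ v=0$, then expansion to second order gives
\[
\E_\QQ[uv]\leq\frac{r-1}2\big(\E_\QQ u^2+\E_\QQ v^2\big)+O(\tau+\eta^{1/2}\tau^{-2}).
\]
Here $(r-1)/2=7/40$. A function bounded by $1$ is bounded by $2$ after its mean is subtracted. It remains to take $\tau=\eta^{1/6}$ and $\eta$ small.
\end{proof}

The following lemma is the step that is special to $\R^3$.

\begin{lemma}\label{lem_span}
There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that, under some probability measure, $(X,Y)$ is $\varepsilon_0$-mixing and $\nu$ is a random unit vector in $\R^3$ with $\E\,\nu\otimes\nu=I/3$. Then the matrices
\[
A=\E[\nu\otimes\nu\mid X],\qquad B=\E[\nu\otimes\nu\mid Y]
\]
satisfy $\E\,\lambda_{\min}(A+B)\geq\varepsilon_0$.
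\end{lemma}

\begin{proof}
Write $\lambda=\lambda_{\min}(A+B)$. Suppose that $(X,Y)$ is $\varepsilon$-mixing and $\E\lambda\leq\varepsilon$. We derive a contradiction for small $\varepsilon$.

The matrices $A,B$ are positive semidefinite with trace one. Put
\[
A_0=A-I/3,\qquad B_0=B-I/3,\qquad S=\E|A_0|^2+\E|B_0|^2.
\]
Both $A_0$ and $B_0$ have mean zero. Applying the mixing property entry by entry, we obtain
\begin{equation}\label{eq_matrix}
\E\langle\Theta,B_0\rangle\leq\tfrac7{40}\big(\E|\Theta|^2+\E|B_0|^2\big)+9\varepsilon
\end{equation}
for every symmetric matrix $\Theta=\Theta(X)$ with entries bounded by $1$.

We first bound $S$ from above. We have $S=\E\langle A_0+B_0,\nu\otimes\nu-I/3\rangle$ and $|\nu\otimes\nu-I/3|^2=2/3$. By the Cauchy--Schwarz inequality and \eqref{eq_matrix} with $\Theta=A_0$,
\begin{equation}\label{eq_Supper}
S^2\leq\tfrac23\,\E|A_0+B_0|^2\leq\tfrac23\big(1+\tfrac7{20}\big)S+O(\varepsilon)=\tfrac9{10}S+O(\varepsilon).
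\end{equation}

For the lower bound, let $\psi=\psi(X)$ be the indicator of the event that the middle eigenvalue of $A$ is at least $\varepsilon^{1/2}$, and let $\theta_X=\E\psi$. Define $\theta_Y$ in the same way from $B$. The smallest eigenvalue of $A$ is at most $\lambda$, so $\tr A^2\geq\frac12-\lambda$. If $\psi=0$, then $\tr A^2\geq1-4\varepsilon^{1/2}$. Since $|A_0|^2=\tr A^2-\frac13$, and likewise for $B$,
\begin{equation}\label{eq_Slower}
S\geq\tfrac43-\tfrac12(\theta_X+\theta_Y)-O(\varepsilon^{1/2}).
\end{equation}

Let $e_X$ be a measurably chosen unit eigenvector for the smallest eigenvalue of $A$, and let $e$ be a unit eigenvector of $A+B$ for $\lambda$. Then $\langle Ae,e\rangle\leq\lambda$ and $\langle Be,e\rangle\leq\lambda$. If $\psi=1$, the first inequality shows that the sine of the angle between $e$ and $e_X$ is at most $\lambda^{1/2}\varepsilon^{-1/4}$. This sine is the operator norm of $e\otimes e-e_X\otimes e_X$. Hence
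\[
\E[\psi\langle Be_X,e_X\rangle]\leq\E[\lambda+\lambda^{1/2}\varepsilon^{-1/4}]=O(\varepsilon^{1/4}).
\]
Now take $\Theta=\frac12\psi\,(I-3e_X\otimes e_X)$ in \eqref{eq_matrix}. We have $|\Theta|^2=\frac32\psi$ and $\langle\Theta,B_0\rangle=\frac12\psi\,(1-3\langle Be_X,e_X\rangle)$. Therefore
\[
\tfrac12\theta_X\leq\tfrac{21}{80}\theta_X+\tfrac7{40}\E|B_0|^2+O(\varepsilon^{1/4}).
\]
As $\frac{14}{19}<\frac34$, this gives $\theta_X\leq\frac34\E|B_0|^2+O(\varepsilon^{1/4})$. By symmetry, $\theta_X+\theta_Y\leq\frac34S+O(\varepsilon^{1/4})$. Inserting this in \eqref{eq_Slower} yields $S\geq\frac{32}{33}-O(\varepsilon^{1/4})$. For small $\varepsilon$ this contradicts \eqref{eq_Supper}.
\end{proof}

Lemma \ref{lem_span} concerns directions only. In the application the normals come with lengths, and these may range over arbitrarily many scales. The next proposition takes the lengths into account. The use of a gain between distant scales in order to sum over them is in the spirit of Christ's passage from restricted weak type to strong type estimates \cite{Ch}.

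Let $U$ be a diffuse random vector such that $\E[\,|U|\mid X]$ and $\E[\,|U|\mid Y]$ are finite almost surely. For $T\in\SL(3)$, set
\[
M_T=\E\left[\frac{TU\otimes TU}{|TU|}\,\middle|\,X\right]+\E\left[\frac{TU\otimes TU}{|TU|}\,\middle|\,Y\right].
\]

\begin{prop}\label{prop_abstract}
Let $s>0$ be a random variable, and let $\Gamma$ be an event satisfying \eqref{eq_hyper} with $\PP(\Gamma)\geq3/4$. Suppose $\theta$ is a number such that, for every $T\in\SL(3)$,
\begin{align}
\E\big[s\,|TU|^{-3}\big]&\leq4\pi,\label{eq_C0}\\
\E\big[\one_\Gamma\,s^{-1}\det M_T\big]&\leq\theta.\label{eq_C2}
\end{align}
Then $\theta\geq c$ for an absolute constant $c>0$.
\end{prop}

\begin{proof}
Let $k=\lfloor\log_2s\rfloor$. Let $k_X$ be the smallest integer $m$ for which $\PP(k>m\mid X)\leq1/4$, and define $k_Y$ in the same way. Then
\begin{equation}\label{eq_quantile}
\PP(k\geq k_X\mid X)>\tfrac14,\qquad\PP(k\geq k_Y\mid Y)>\tfrac14.
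\end{equation}
For integers $i,j\geq0$ and $l\in\mathbb Z$, put
\[
G_{ijl}=\Gamma\cap\{k=l,\ k_X=l+i,\ k_Y=l+j\},\qquad\delta_{ijl}=\PP(G_{ijl}).
\]
Each of the events $\Gamma^c$, $\{k>k_X\}$, $\{k>k_Y\}$ has probability at most $1/4$. Hence
\begin{equation}\label{eq_total}
\sum_{i,j,l}\delta_{ijl}\geq\tfrac14.
\end{equation}
For fixed $i,j$, by \eqref{eq_hyper} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_suml}
\sum_l\delta_{ijl}^{2/3}\leq C\sum_l\PP(k_X=l+i)^{1/2}\,\PP(k_Y=l+j)^{1/2}\leq C.
\end{equation}
We claim that
\begin{equation}\label{eq_claim}
\delta_{ijl}^{644}\leq C\,\theta\,2^{-\max(i,j)/3}.
\end{equation}
Once this is shown, \eqref{eq_total} and \eqref{eq_suml} give
\[
\tfrac14\leq C\sum_{i,j\geq0}\sup_l\delta_{ijl}^{1/3}\leq C\,\theta^{1/1932},
\]
which proves the proposition.

To prove \eqref{eq_claim}, fix $i,j,l$ with $\delta_{ijl}>0$ and write $G=G_{ijl}$. Lemma \ref{lem_mixing} provides a probability measure $d\QQ=q\,d\PP$ under which $(X,Y)$ is $\varepsilon_0$-mixing, with
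\[
q\leq R\,\one_G,\qquad R=C\delta_{ijl}^{-161}.
\]
The vector $U$ is still diffuse under $\QQ$. By Lemma \ref{lem_isotropic}, choose $T\in\SL(3)$ such that $\nu=TU/|TU|$ satisfies $\E_\QQ\,\nu\otimes\nu=I/3$. Let $A,B$ be the matrices of Lemma \ref{lem_span}, formed with respect to $\QQ$.

Let $c_1>0$ be a small absolute constant, and let $N=\{|TU|^3<c_1s/R\}$. By \eqref{eq_C0},
\begin{equation}\label{eq_N}
\PP(N)\leq4\pi c_1/R,\qquad\QQ(N)\leq4\pi c_1.
\end{equation}
Put $A'=\E_\QQ[\one_{N^c}\,\nu\otimes\nu\mid X]$ and $B'=\E_\QQ[\one_{N^c}\,\nu\otimes\nu\mid Y]$. Then $A-A'\leq\QQ(N\mid X)I$, and likewise for $B$. So Lemma \ref{lem_span} gives $\E_\QQ\lambda_{\min}(A'+B')\geq\varepsilon_0/2$ if $c_1$ is small. Since $\lambda_{\min}(A'+B')\leq1$, the inequality
\begin{equation}\label{eq_good1}
A'+B'\geq\tfrac14\varepsilon_0I
\end{equation}
holds with $\QQ$ probability at least $\varepsilon_0/4$. Consider also the four conditions
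\begin{equation}\label{eq_good2}
\E[q\mid X]\geq c_1,\quad\E[q\mid Y]\geq c_1,\quad\PP(N\mid X)\leq\tfrac18,\quad\PP(N\mid Y)\leq\tfrac18.
\end{equation}
Each of the first two fails with $\QQ$ probability at most $c_1$. By \eqref{eq_N}, each of the last two fails with $\QQ$ probability at most $8R\,\PP(N)\leq32\pi c_1$. Thus, for small $c_1$, the event $G'\subset G$ on which \eqref{eq_good1} and \eqref{eq_good2} hold has $\QQ(G')\geq\varepsilon_0/8$. Consequently
\begin{equation}\label{eq_Gprime}
\PP(G')\geq c/R.
\end{equation}

We now estimate $M_T$ on $G'$. On $G\setminus N$ we have $|TU|\geq(c_12^l/R)^{1/3}$. Also $\one_G\geq q/R$. Therefore
\[
\E\big[\,|TU|\,\nu\otimes\nu\mid X\big]\geq(c_12^l/R)^{1/3}R^{-1}\,\E[q\mid X]\,A',
\]
and likewise for $Y$. By \eqref{eq_good1} and \eqref{eq_good2},
\[
\lambda_{\min}(M_T)\geq c\,2^{l/3}R^{-4/3}\quad\text{on }G'.
\]
By \eqref{eq_quantile} and \eqref{eq_good2}, on $G'$ the event $\{k\geq k_X\}\setminus N$ has conditional probability at least $1/8$ given $X$. The same holds for $Y$. Hence
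\[
\tr M_T=\E[\,|TU|\mid X]+\E[\,|TU|\mid Y]\geq c\,2^{(l+\max(i,j))/3}R^{-1/3}\quad\text{on }G'.
\]
Finally, $\det M_T\geq\frac13\lambda_{\min}(M_T)^2\tr M_T$, and $s<2^{l+1}$ on $G'$. So \eqref{eq_C2} and \eqref{eq_Gprime} give
\[
\theta\geq c\,R^{-4}\,2^{\max(i,j)/3},
\]
which is \eqref{eq_claim}.
\end{proof}

\section{The Endpoint Estimate in $\R^3$}\label{sec_endpoint}

In this section Theorem \ref{thm_main} will be proved. Hypotheses \eqref{eq_C0} and \eqref{eq_C2} play the roles of the two factors in \eqref{eq_zhao}: the first comes from $C_0$, and the second from $C_2$. We begin with an a priori estimate.

\begin{prop}\label{prop_apriori}
Let $K\subset\R^3$ be a convex body, and let $d\eta=w\,d\HH^2$ on $\partial K$, where $w$ is a Borel function with $0\leq w\leq H_K^{1/4}$. If the norm $Q$ of convolution with $\eta$ from $L^{4/3}$ to $L^4$ is finite, then $Q\leq C$.
\end{prop}

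\begin{proof}
Assume $Q>0$. Choose Borel functions $f_1,f_2\geq0$ with $\|f_1\|_{4/3}=\|f_2\|_{4/3}=1$ and
\[
\Lambda:=\int_{\R^3}\int_{\partial K}f_1(x)f_2(x-z)\,d\eta(z)\,dx\geq Q/2.
\]
Let $(X,Z)$ be a random point of $\R^3\times\partial K$ with density
\[
\rho(x,z)=\Lambda^{-1}f_1(x)f_2(x-z)w(z)
\]
with respect to $dx\,d\HH^2(z)$, and let $Y=X-Z$. Let $\alpha,\beta$ be the densities of $X,Y$, and let $\zeta$ be the density of $Z$ with respect to $\HH^2$.

From now on, $\alpha$ and $f_1$ are evaluated at $X$; $\beta$ and $f_2$ at $Y$; $\zeta$, $H_K$ and $\nu_K$ at $Z$; and $\rho$ at $(X,Z)$, unless an argument is shown. The scalars among these are almost surely positive and finite. Define
\[
U=\frac{\alpha\beta}{\rho}\,\nu_K,\qquad s=\frac{H_K}{\zeta}\left(\frac{\alpha\beta}{\rho}\right)^3,\qquad
\Gamma=\big\{f_1^{4/3}\leq8\alpha,\ f_2^{4/3}\leq8\beta\big\}.
\]
We verify the hypotheses of Proposition \ref{prop_abstract}.

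By \eqref{eq_gauss}, $U$ is diffuse. The integral of $\alpha$ over the set where $8\alpha<f_1^{4/3}$ is at most $1/8$, and similarly for $\beta$. So $\PP(\Gamma)\geq3/4$. By the definition of $Q$, for Borel functions $a,b\geq0$,
\begin{align*}
\E[\one_\Gamma\,a(X)b(Y)]
&\leq\frac Q\Lambda\left(\int a(x)^{4/3}\,8\alpha(x)\,dx\right)^{3/4}\left(\int b(y)^{4/3}\,8\beta(y)\,dy\right)^{3/4}.
\end{align*}
Since $2\cdot8^{3/2}<50$, the event $\Gamma$ satisfies \eqref{eq_hyper}.

Let $T\in\SL(3)$. By \eqref{eq_ellipsoid},
\[
\E\big[s|TU|^{-3}\big]=\E\left[\frac{H_K}{\zeta\,|T\nu_K|^3}\right]\leq\int_{\partial K}|T\nu_K|^{-3}H_K\,d\HH^2\leq4\pi.
\]
This is \eqref{eq_C0}.

Let $L=\{u:|Tu|\leq1\}$. Given $X=x$, the density of $Z$ is $\rho(x,z)/\alpha(x)$. Given $Y=y$, it is $\rho(y+z,z)/\beta(y)$. It follows that
\[
M_T\leq T\big(\mathcal A_L\beta(X)+\mathcal B_L\alpha(Y)\big)T^t.
\]
In particular, the conditional expectations of $|U|$ are finite. Apply \eqref{eq_det2} for each $z_0\in\partial K$, and integrate against $\zeta(z_0)\,d\HH^2(z_0)$. This gives
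\begin{equation}\label{eq_averaged}
\E\left[\frac\zeta\rho\det M_T\right]\leq V(2L)=8\omega_3.
\end{equation}
Since $w^4\leq H_K$, on $\Gamma$ we have
\[
\frac{s\zeta}{\rho}=\frac{H_K(\alpha\beta)^3}{\rho^4}\geq\Lambda^4\frac{(\alpha\beta)^3}{(f_1f_2)^4}\geq8^{-6}\Lambda^4.
\]
Together with \eqref{eq_averaged}, this shows that \eqref{eq_C2} holds with $\theta=8^7\omega_3\Lambda^{-4}$.

Proposition \ref{prop_abstract} now gives $\Lambda\leq C$, and hence $Q\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We treat graphs first. Let $\phi$ be convex on an open convex set $D\subset\R^2$, and let $\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$. Choose a compact convex set $D'\subset D$ whose interior contains the support of $\chi$. For large $j$, let $\phi_j$ be the sum of $|t|^2/j$ and the mollification of $\phi$ at scale $1/j$. In a neighborhood of $D'$, the function $\phi_j$ is smooth and has positive definite Hessian. Its graph over $D'$ is part of the boundary of the convex body
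\[
K_j=\Big\{(t,\tau):t\in D',\ \phi_j(t)\leq\tau\leq1+\max_{D'}\phi_j\Big\}.
\]
Let $\eta_j$ be the measure $\chi(\det\nabla^2\phi_j)^{1/4}dt$ on this graph. By \eqref{eq_graph}, $\eta_j\leq\mu_{K_j}$. By Theorem \ref{thm_littman}, convolution with $\eta_j$ is bounded from $L^{4/3}$ to $L^4$. By Proposition \ref{prop_apriori}, its norm is at most $C$.

On $D'$ we have $\phi_j\to\phi$ uniformly and $\nabla^2\phi_j\to\nabla^2\phi$ almost everywhere. Let $\eta$ be the measure $\chi(\det\nabla^2\phi)^{1/4}dt$ on the graph of $\phi$. For continuous $f\geq0$ with compact support, Fatou's lemma gives $\eta*f\leq\liminf_j\eta_j*f$, and then $\|\eta*f\|_4\leq C\|f\|_{4/3}$. This extends to lower semicontinuous $f\geq0$ by monotone convergence, and to all Borel $f\in L^{4/3}$ by majorization. Letting $\chi$ increase to $1$ proves the statement about graphs.

Now let $K\subset\R^3$ be a convex body. By \eqref{eq_gauss}, $\mu_K$ is concentrated on the regular boundary points whose normal is not horizontal. Such points lie over the interior of the projection of $K$ to the horizontal plane. Thus, by \eqref{eq_graph}, $\mu_K$ is the sum of two measures of the kind just treated, one of them reflected. This proves \eqref{eq_main}.
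\end{proof}

Since $\mu_{1,K}=\mu_K$, Theorem \ref{thm_main} and Lemma \ref{lem_monotone} give the remaining case $n=3$, $1\leq p<2$ of Theorem \ref{thm_Lp}.

\begin{remark}\label{rem_higher}
The analogue of Lemma \ref{lem_span} fails in $\R^4$. Let $X,Y$ be independent and uniformly distributed on the unit circle, and let $\nu=X\otimes Y\in\R^2\otimes\R^2$. Then $\E\,\nu\otimes\nu=I/4$, but $A+B$ annihilates $X^\perp\otimes Y^\perp$. This is an obstruction to the method. It does not disprove \eqref{eq_problem} for $n\geq4$.
\end{remark}

\section{A Further Application of Theorem \ref{thm_main}}\label{sec_further}

Oberlin \cite{Ob00} observed that a convolution estimate restricts the measure of parallelepipeds. On convex surfaces in $\R^3$, his necessary condition turns out to be sufficient. For smooth submanifolds, the implication from (2) to (3) below is due to Oberlin \cite{Ob03} and Gressman \cite{Gr19}.

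\begin{theorem}
Let $K\subset\R^3$ be a convex body and let $\eta$ be a finite Borel measure on $\partial K$. The following conditions are equivalent, and the optimal constants $A_1,A_2,A_3$ agree up to absolute factors:
\begin{enumerate}
\item $\|\eta*f\|_4\leq A_1\|f\|_{4/3}$ for all $f$;
\item $\eta(\Pi)\leq A_2V(\Pi)^{1/2}$ for every parallelepiped $\Pi$;
\item $\eta\leq A_3\mu_K$.
\end{enumerate}
In particular, $\Omega(K)$ is comparable to the supremum of the total masses of the measures on $\partial K$ that satisfy (1) with $A_1=1$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm_main}, (3) implies (1). If $f=\one_{\Pi-\Pi}$, then $\eta*f\geq\eta(\Pi)$ on $\Pi$. Hence (1) implies (2), with $A_2=8^{3/4}A_1$.

Suppose (2) holds. Condition (3) is local. So we may work on a part of $\partial K$ that is the graph of a convex function $\phi$ over an open disc $D$. Let $\bar\eta$ be the projection to $D$ of the restriction of $\eta$ to this part. For $t\in D$, let $\psi_t\geq0$ be the difference between $\phi$ and a supporting affine function at $t$. Write $B[t,r]$ for the closed disc with center $t$ and radius $r$, and $\Delta\phi$ for the measure $\tr D^2\phi$.

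We first show that $\bar\eta$ is absolutely continuous. The mean $m(r)$ of $\psi_t$ over the boundary of $B[t,r]$ is convex and nondecreasing in $r$, with $m(0)=0$. Hence
\[
m(r)\leq r\,m'(r+)=\frac1{2\pi}\Delta\phi(B[t,r]).
\]
Since $\psi_t$ is subharmonic, $\psi_t\leq4m(2r)\leq\Delta\phi(B[t,2r])$ on $B[t,r]$ whenever $B[t,2r]\subset D$. So (2) gives
\[
\bar\eta(B[t,r])\leq2A_2\,r\,\Delta\phi(B[t,2r])^{1/2}.
\]
Let $N\subset D$ be a compact set of Lebesgue measure zero. Cover $N$ by those discs $B[t,r]$, $t\in r\mathbb Z^2$, that meet it. Their number $n_r$ satisfies $n_rr^2\to0$ as $r\to0$. The doubled discs have bounded overlap and, for small $r$, lie in a fixed compact set $D'\subset D$. By the Cauchy--Schwarz inequality,
\[
\bar\eta(N)\leq CA_2\,(n_rr^2)^{1/2}\,\Delta\phi(D')^{1/2}\longrightarrow0.
\]
Thus $\bar\eta$ has a density $w$.

Let $t$ be a Lebesgue point of $w$ at which $\phi$ is twice differentiable in Alexandrov's sense, and let $P=\nabla^2\phi(t)+\varepsilon I$. The parallelogram $E_r=t+rP^{-1/2}[-1,1]^2$ has area $a_r=4r^2(\det P)^{-1/2}$. For small $r$ we have $0\leq\psi_t\leq2r^2$ on $E_r$. By (2),
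\[
\bar\eta(E_r)\leq A_2(2r^2a_r)^{1/2}\leq A_2\,a_r(\det P)^{1/4}.
\]
Divide by $a_r$, let $r\to0$, and then let $\varepsilon\to0$. This shows that $w\leq A_2(\det\nabla^2\phi)^{1/4}$ almost everywhere. By \eqref{eq_graph}, condition (3) holds with $A_3=A_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R. Ahlswede and P. G\'acs, \emph{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann. Probab. 4 (1976), 925--939.

\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang, and G. Zhang, \emph{Affine images of isotropic measures}, J. Differential Geom. 99 (2015), 407--442.

\bibitem{CZ} A. Carbery and S. Ziesler, \emph{Restriction and decay for flat hypersurfaces}, Publ. Mat. 46 (2002), 405--434.

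\bibitem{Ch} M. Christ, \emph{Quasiextremals for a Radon-like transform}, arXiv:1106.0722.

\bibitem{Dr} S. W. Drury, \emph{Degenerate curves and harmonic analysis}, Math. Proc. Cambridge Philos. Soc. 108 (1990), 89--96.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{Gr13} P. T. Gressman, \emph{Uniform sublevel Radon-like inequalities}, J. Geom. Anal. 23 (2013), 611--652.

\bibitem{Gr19} P. T. Gressman, \emph{On the Oberlin affine curvature condition}, Duke Math. J. 168 (2019), 2075--2126.

\bibitem{Hug} D. Hug, \emph{Contributions to affine surface area}, Manuscripta Math. 91 (1996), 283--301.

\bibitem{LO} S. Lee and S. Oh, \emph{Damping oscillatory integrals of convex analytic functions}, arXiv:2505.15492.

\bibitem{Lei} K. Leichtwei{\ss}, \emph{Zur Affinoberfl\"ache konvexer K\"orper}, Manuscripta Math. 56 (1986), 429--464.

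\bibitem{Li} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$}, arXiv:2210.15015.

\bibitem{Lit} W. Littman, \emph{$L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. 23, Amer. Math. Soc., 1973, 479--481.

\bibitem{LR} M. Ludwig and M. Reitzner, \emph{A characterization of affine surface area}, Adv. Math. 147 (1999), 138--172.

\bibitem{Lu91} E. Lutwak, \emph{Extended affine surface area}, Adv. Math. 85 (1991), 39--68.

\bibitem{Lu96} E. Lutwak, \emph{The Brunn--Minkowski--Firey theory II: Affine and geominimal surface areas}, Adv. Math. 118 (1996), 244--294.

\bibitem{LYZ} E. Lutwak, D. Yang, and G. Zhang, \emph{A new ellipsoid associated with convex bodies}, Duke Math. J. 104 (2000), 375--390.

\bibitem{Ob99} D. M. Oberlin, \emph{Convolution with affine arclength measures in the plane}, Proc. Amer. Math. Soc. 127 (1999), 3591--3592.

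\bibitem{Ob00} D. M. Oberlin, \emph{Convolution with measures on hypersurfaces}, Math. Proc. Cambridge Philos. Soc. 129 (2000), 517--526.

\bibitem{Ob03} D. M. Oberlin, \emph{Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. 51 (2003), 13--26.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

\bibitem{SW} C. Sch\"utt and E. Werner, \emph{The convex floating body}, Math. Scand. 66 (1990), 275--290.

\bibitem{Sj} P. Sj\"olin, \emph{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$}, Studia Math. 51 (1974), 169--182.

\bibitem{Ty} D. E. Tyler, \emph{A distribution-free $M$-estimator of multivariate scatter}, Ann. Statist. 15 (1987), 234--251.

\bibitem{Zh} Y. Zhao, \emph{On $L_p$ affine surface area and curvature measures}, arXiv:1509.05485.

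\end{thebibliography}
\end{document}
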